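# An Asymptotically Optimal Labeling Scheme for Graphs of Bounded Stack or Queue Number

Claude

*Autonomous unpublished manuscript*

## Abstract

An *adjacency labeling scheme* gives every vertex of a graph a bit string, so that two strings alone reveal whether their vertices are adjacent. Distinguishing $n$ vertices already takes about $\log_2 n$ bits. A central question is which structures can be represented at essentially no further cost.

Labels of $(1+o(1))\log_2 n$ bits are known for adjacency and ancestry in trees, for planar graphs and, since 2026, for all proper minor-closed classes. These schemes rely on decompositions that exist only in graphs with small separators.

In this paper we obtain labels of $(1+o(1))\log_2 n$ bits for all graphs of bounded stack number (book thickness) or bounded queue number. Equivalently, these graphs have induced-universal graphs with $n^{1+o(1)}$ vertices. They include every proper minor-closed class, and they also include expanders. For bounded queue number, the same label size suffices for every fixed first-order query. The proof combines the flatness of monotone functions at most scales, Behrend's progression-free coloring, and Brouwer's fixed point theorem.

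## 1 Introduction

### 1.1 Background

We consider the following problem. The $n$ vertices of a graph lie on a line, and its edges are divided into $k$ *pages*. Each page is either a *stack*, in which no two edges cross, or a *queue*, in which no two edges nest. How many bits must each vertex receive so that adjacency can be decided from two labels? Such layouts are classical [3, 21], and the least number of stacks (queues) that a graph needs is its *stack number* (*queue number*). All logarithms are in base 2, except for $\ln$.

Arranging vertices on a line is one of the oldest ways to obtain short labels. Kannan, Naor and Rudich [22] decided ancestry in trees with $2\log n$ bits by storing two positions in a depth-first order. Fraigniaud and Korman [17] reduced this to $\log n+O(\log\log n)$ bits (see also [9]). In their scheme a node pays for its own position only once. A second interval, which contains its own, is then described by a few additional digits.

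For adjacency, labels of $\log n+o(\log n)$ bits were obtained for forests (see [1]), for bounded treewidth [18], for planar graphs [12, 19], and recently for every proper minor-closed class [13]. The last paper asks which other hereditary classes admit such labels.

Graphs with few pages are a natural next case, since every proper minor-closed class has bounded queue number [14]. A single page is a planar graph, and so is the union of two stacks. Concatenating labels therefore gives $(k+o(1))\log n$ bits for $k$ pages, and $(\lceil k/2\rceil+o(1))\log n$ bits for $k$ stacks. We know of no better earlier bounds.

There is a clear obstacle to the existing methods. Two queues, or three stacks, suffice to lay out bounded-degree expanders [6, 15]. In an expander no arrangement on a line keeps most neighbors close together, and there are no small separators on which to recurse.

### 1.2 Our results

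We construct an adjacency labeling scheme for $n$-vertex graphs with $k\le\log n$ pages, with label size

$$\log n+O\!\left(\frac{k\log n}{\sqrt{\log\log n}}\right)$$

(Theorem 1). Stacks and queues may be mixed. For every fixed $k$, the leading constant thus drops from order $k$ to the optimal value 1. The decoder runs in time polynomial in $\log n$, and it also recovers the order of the two vertices on the line.

It is essential that the pages share one order. A perfect matching fits on one page, but unions of three arbitrary perfect matchings need $(3/2-o(1))\log n$ bits, by counting.

For bounded queue number, we extend the result to every fixed first-order query, with any number of arguments (Theorem 3). Examples are whether two vertices are at distance at most ten, and whether three vertices have a common red neighbor. In particular, all such queries have labels of $(1+o(1))\log n$ bits on every proper minor-closed class.

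The result has two limitations. On minor-closed classes, our second-order term is larger than the $O(\log^{3/4}n)$ of [13]. Also, the worst-case label size is obtained from a fixed point theorem, and we do not know how to find these labels in polynomial time. The same bound on the *average* label size is achieved in polynomial time.

### 1.3 Related work

Bonnet, Geniet, Kim, Thomassé and Watrigant [5] showed that bounded stack or queue number implies bounded twin-width. They conjectured that all classes of bounded twin-width have labels of $(1+o(1))\log n$ bits. Theorem 1 proves the stack and queue cases of that statement. Neither case contains the other [11, 29]. Merely having few graphs is not enough for such a result: for every $c$, some monotone class with $2^{O(n)}$ unlabeled $n$-vertex graphs needs more than $c\log n$ bits [4]. Labels of $O(\log n)$ bits for first-order queries were studied in [8].

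Several of our ingredients are known.

- Testing a linear equation with Behrend's construction [2] is the idea behind the "exactly $N$" protocol of Chandra, Furst and Lipton [7].
- The near-linearity of a function at most locations and scales is known as quantitative differentiation (see, e.g., [10]). We prove the elementary version that we need.
- Weighted positions are encoded as in [20], heavy paths come from [26], and our fixed point map is of the kind used by Nash [23].

## 2 Preliminaries

The vertex set is $V=\{1,\dots,n\}$, in the order of the layout. Smaller graphs are padded with isolated vertices. An edge is written $(u,v)$ with $u<v$. Two edges $(u,v)$ and $(u',v')$ *cross* if $u<u'<v<v'$, and *nest* if $u<u'<v'<v$. Let $\mathcal G(n,k)$ be the family of graphs with at most $n$ vertices that have a layout with $k$ pages.

A labeling scheme $(\mathcal M,\mathcal D)$ consists of two parts.

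1. The *marker* $\mathcal M$ receives a graph and gives its vertices distinct labels $L(v)$.
2. The *decoder* $\mathcal D$ receives the labels of the queried vertices and answers the query. It knows $n$, but not the graph.

The *label size* is the largest length of a label. An adjacency scheme of label size $\ell$ yields a graph on fewer than $2^{\ell+1}$ vertices that contains every member of the family as an induced subgraph [22].

**Notations.** For nonempty $X,Y\subseteq V$, write $X\prec Y$ if $\max X<\min Y$. The length of a real interval $I$ is $|I|$. For a function $\omega$ on $V$, let $\omega(X)=\sum_{v\in X}\omega(v)$. We assume that $n$ exceeds a sufficiently large absolute constant, since otherwise all statements are trivial. Set

$$\lambda=\log\log n,\qquad B=\lfloor\log^{1/5}n\rfloor,\qquad h=\lceil\log_B(2n)\rceil,\qquad \Delta=\frac{\log n}{\sqrt\lambda}.$$

Then $h=O(\log n/\lambda)$, and each of $\lambda$, $h\sqrt\lambda$ and $\log^{4/5}n$ is $O(\Delta)$.

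We use the following form of Behrend's construction.

**Lemma 1.** *There is a coloring $\chi$ of $\{0,\dots,4B-1\}$ by strings of $O(\sqrt\lambda)$ bits such that $\alpha+\gamma=2\beta$ and $\chi(\alpha)=\chi(\beta)=\chi(\gamma)$ imply $\alpha=\gamma$.*

**Proof.** Let $d=\lceil\sqrt{\log(4B)}\rceil$, and write each number with $d$ digits in base $2^d$. Its color consists of the parities of its digits and the sum of their squares. This takes $O(d)$ bits.

Under the hypothesis, the digits $\alpha_i$ and $\gamma_i$ have equal parity. So the numbers $(\alpha_i+\gamma_i)/2$ are valid digits, and they are the digits $\beta_i$ of $\beta$. Hence

$$\sum_i(\alpha_i-\gamma_i)^2=2\sum_i\alpha_i^2+2\sum_i\gamma_i^2-4\sum_i\beta_i^2=0.\qquad\Box$$

## 3 Replacing interval containment by a ladder test

Our decoder will never learn where the neighbors of a vertex are. It will only verify, one digit at a time, that two given vertices have the same place in two monotone sequences.

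**Definition 1.** A *ladder* is a sequence $(X_1,Y_1),\dots,(X_q,Y_q)$ of pairs of nonempty subsets of $V$, called *rungs*. Its two *sides* are $(X_1,\dots,X_q)$ and $(Y_1,\dots,Y_q)$. Each side $(Z_1,\dots,Z_q)$ must be *increasing*, $Z_1\prec\dots\prec Z_q$, or *decreasing*, $Z_q\prec\dots\prec Z_1$. The two sides may share vertices.

The ladder *joins* the ordered pair $(x,y)$ if $x\in X_j$ and $y\in Y_j$ for some $j$. Its *span* is the smallest set of consecutive vertices that contains all its sets.

A *row* is a set of ladders with pairwise disjoint spans. It joins a pair if one of its ladders does. In a family of rows, a *slot* of a vertex $v$ is a ladder together with a side on which $v$ occurs. Each slot of $v$ determines one rung. The *load* of the family is the largest number of slots of a vertex.

To test whether two vertices are on the same rung, we name the rungs by words.

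**Definition 2.** A *coding* of a ladder gives each rung a word over $\{0,\dots,B-1\}$ of length at most $h$, and a *tag*. Distinct rungs must differ in the word or in the tag. The coding also specifies two *offset* functions $o_X,o_Y$, from words of length less than $h$ to $\{0,\dots,B-1\}$.

For a rung with word $w=w_1\cdots w_\ell$, let $w_{<i}=w_1\cdots w_{i-1}$. Its *masked digits* on side $Z\in\{X,Y\}$, and its *checks*, are

$$z_i=w_i+o_Z(w_{<i}),\qquad c_i=\chi\big(2w_i+o_X(w_{<i})+o_Y(w_{<i})\big)\qquad(1\le i\le\ell).$$

**Definition 3.** Consider two rungs of a coded ladder. Let $z_i$ be the masked digits of the first on side $X$, and $z'_i$ those of the second on side $Y$. Let $c_i$ and $c'_i$ be their checks. The *decoding conditions* are:

- **D1:** the two words have the same length, and the two tags are equal;
- **D2:** $c_i=c'_i=\chi(z_i+z'_i)$ for every $i$.

**Claim 1.** *The decoding conditions hold if and only if the two rungs are the same.*

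**Proof.** For equal rungs, they hold by definition. Conversely, suppose that they hold for rungs with words $w$ and $w'$. Assume by induction that $w_{<i}=w'_{<i}$, and put $S=o_X(w_{<i})+o_Y(w_{<i})$. By D2, the three numbers

$$2w_i+S,\qquad w_i+w'_i+S,\qquad 2w'_i+S$$

have the same color. Lemma 1 gives $w_i=w'_i$. Thus $w=w'$, and the tags agree by D1. $\Box$

All the checks of a rung take only $O(h\sqrt\lambda)=O(\Delta)$ bits. Its masked digits, however, can take about $\log n$ bits, and a vertex has several slots. Our marker will choose positions and codings so that the masked digits of *every* slot can be recovered from the *single* position of the vertex, with little advice.

## 4 The $\log n+o(\log n)$ labeling scheme

Our main result is the following.

**Theorem 1.** *For $1\le k\le\log n$, the family $\mathcal G(n,k)$ has an adjacency labeling scheme with label size $\log n+O(k\log n/\sqrt{\log\log n})$ and query time $(\log n)^{O(1)}$. In particular, for fixed $k$ it has an induced-universal graph with $n^{1+o(1)}$ vertices.*

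We derive it from a statement about ladders.

**Theorem 2.** *There is a decoder, depending only on $n$, with the following property. For every numbered family of at most $\log^3 n$ rows of load at most $s$, where $s\ge1$, the vertices can be given distinct labels of $\log n+O(s\Delta)$ bits. From $L(x)$ and $L(y)$, the decoder finds which rows join $(x,y)$, and whether $x<y$, in time $(\log n)^{O(1)}$.*

### 4.1 From pages to rows

**Claim 2.** *Let $(x_1,y_1),\dots,(x_t,y_t)$ be distinct pairs such that each of the sequences $(x_i)$ and $(y_i)$ is non-decreasing or non-increasing. Then these are exactly the pairs joined by at most two ladders.*

**Proof.** Let $E_1$ consist of the pairs that are the last in the list with their first coordinate. Any other pair is followed by a pair with the same first coordinate, hence with a different second coordinate. It is therefore the last with its second coordinate.

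The pairs of $E_1$ have distinct first coordinates. Group them by their second coordinate, obtaining rungs of the form $(X,\{y\})$. By monotonicity, these rungs form a ladder. The remaining pairs have distinct second coordinates, and are treated symmetrically. $\Box$

List the edges of a queue lexicographically. Their right ends are non-decreasing, since no two edges nest. By Claim 2, a queue is described by at most two rows, of load at most 4.

**Claim 3.** *The edges of a stack are exactly the pairs joined by a family of $O(\log n)$ rows of load at most 8.*

**Proof.** View each edge as a segment of the real line. Two edges of the stack either have disjoint interiors, or one contains the other. They therefore form a rooted forest, in which the parent of an edge is the smallest edge properly containing it.

For each non-leaf, select a child with the most descendants. This partitions the forest into *heavy paths*. The *top* of a heavy path is its longest edge. Its *rank* is the number of other heavy paths met on the way from its top to the root. Subtree sizes at least double from an unselected child to its parent, and there are fewer than $n^2$ edges. So all ranks are less than $2\log n$.

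Let $f(u)$ be the longest edge with left end $u$, and $g(v)$ the longest edge with right end $v$. Every edge $e=(u,v)$ equals $f(u)$ or $g(v)$, since otherwise these two would cross. We distinguish three types of edges.

*Type 0: $e$ is on the same heavy path as both $f(u)$ and $g(v)$.* Going down a heavy path, left ends do not decrease and right ends do not increase. By Claim 2, the type 0 edges of a heavy path give at most two ladders. Their spans lie within its top.

*Type 1: $e$ is not on the heavy path of $g(v)$.* In this case $e=f(u)$. The edges with right end $v$ form a downward path in the forest, starting at $g(v)$. Those of type 1, if there are any, form a final segment of this path, and the longest of them is the top of a heavy path. Together they give a ladder with a single rung $(X,\{v\})$, whose span is that top. Assign the ladder to that heavy path. A heavy path receives at most one such ladder, because its top determines $v$.

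*Type 2: $e$ is not on the heavy path of $f(u)$.* This is symmetric to type 1.

Each heavy path now has at most four ladders, all lying within its top. Number them from 1 to 4. The tops of the heavy paths of a given rank have disjoint interiors. List these tops from left to right. Those in odd positions are pairwise disjoint, as are those in even positions. Thus each choice of a rank, a parity and a ladder number gives a row. There are $O(\log n)$ rows.

It remains to count the slots of a vertex $u$. It is a left end of type 0 edges only on the heavy path of $f(u)$, and a right end only on that of $g(u)$. This gives at most four slots. It is the right end in at most one ladder of type 1. It is the left end of at most one edge of type 1, namely $f(u)$. This gives two more slots, and type 2 gives another two. $\Box$

Hence the edges of a graph in $\mathcal G(n,k)$ are the pairs joined by $O(k\log n)\le\log^3 n$ rows of load at most $8k$. Two vertices are adjacent exactly when some row joins them, in one order or the other. So Theorem 2 implies Theorem 1. We now prove Theorem 2.

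### 4.2 The marker algorithm $\mathcal M$

The test of Section 3 assumes that two slots belong to the same ladder. To verify this too, we give each row an *outer ladder*. It has one rung for each ladder of the row, from left to right, namely the pair $(\bigcup_j X_j,\bigcup_j Y_j)$. Both its sides are increasing, because the spans in a row are disjoint.

Add each outer ladder to the family as a new row. This at most doubles the number of rows and the load. From now on, $r$ and $s$ denote these two parameters for the enlarged family, which we may assume contains a ladder. We have $r\le2\log^3n$ and $s\le2r$.

The construction depends on a probability distribution $\mu$ on $V$. We describe it for an arbitrary $\mu$, and choose $\mu$ in Section 4.2.4.

#### 4.2.1 The position assignment

Give each vertex the *weight* $\omega(v)=\mu(v)+1/n$, so that $\omega(V)=2$. The weight of a rung is $\rho_j=\omega(X_j)+\omega(Y_j)$. The weight of a ladder $\mathcal L$ is $\rho(\mathcal L)=\sum_j\rho_j$. We have

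$$\rho_j\ge 2/n,\qquad \rho(\mathcal L)\le4,\qquad \sum_{\mathcal L}\rho(\mathcal L)\le2s.\tag{1}$$

Define the *mass* $m(v)$ as follows. Start from $m=\omega$. Then, for each rung of each ladder, add $\rho_j$ to the mass of $\min X_j$, and add $\rho_j$ to the mass of $\min Y_j$. The total mass $M$ is at most $2+4s$, so $\log M=O(\lambda)$. Let $H(\mathcal L)$ be the mass of the span of $\mathcal L$. Since the spans in a row are disjoint,

$$\sum_{\mathcal L}H(\mathcal L)\le rM.\tag{2}$$

Cut $[0,M)$ into consecutive half-open intervals $J(1),\dots,J(n)$ with $|J(v)|=m(v)$. Put $d(v)=\lceil\log(2/\omega(v))\rceil$. Since $2^{-d(v)}<m(v)$, the interval $J(v)$ contains a multiple of $2^{-d(v)}$. Choose one as the *position* $p(v)$.

Positions are strictly increasing in $v$. The position is described exactly by the two integers $d(v)$ and $2^{d(v)}p(v)$, which take

$$\log(1/\omega(v))+O(\lambda)\ \text{bits}.\tag{3}$$

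#### 4.2.2 The word assignment

Fix a ladder $\mathcal L$ with $q$ rungs. Cut $[0,1)$ into consecutive half-open intervals $T_1,\dots,T_q$ with $|T_j|=\rho_j/\rho(\mathcal L)$. By (1), $|T_j|\ge1/(2n)$.

Each side $(Z_1,\dots,Z_q)$ defines a monotone function on $[0,1]$, as follows. Let $Q_j$ be the union of the intervals $J(v)$, where $v$ runs from $\min Z_j$ to the vertex just before the next set of this side to the right. If there is no such set, $v$ stops at $\max Z_j$. Then $Q_j$ contains the positions of all vertices of $Z_j$, and $|Q_j|\ge m(\min Z_j)\ge\rho_j$.

If the side is increasing, $Q_1,\dots,Q_q$ are consecutive intervals from left to right. If it is decreasing, we replace $Q_j$ by $-Q_j$ and $p(v)$ by $-p(v)$ whenever we work with this side. The same is then true.

Let $P$ be the continuous increasing function that maps the closure of each $T_j$ linearly onto the closure of $Q_j$. The *slope* of an interval $C\subseteq[0,1)$ is

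$$a(C)=\frac{|P(C)|}{|C|}=\sum_j\frac{|C\cap T_j|}{|C|}\cdot\frac{|Q_j|}{|T_j|}.\tag{4}$$

It satisfies

$$2/n\le\rho(\mathcal L)\le a(C)\le2nM,\qquad a([0,1))\le H(\mathcal L).\tag{5}$$

For $0\le i\le h$, cut $[0,1)$ into $B^i$ equal half-open *cells of level $i$*. Through base-$B$ expansions, we identify these cells with the words of length $i$. A cell $C$ of level less than $h$ contains $B$ cells of the next level, its *children*.

Call $C$ *flat* if $|a(D)/a(C)-1|\le1/B$ for every child $D$. Call a cell of positive level *good* if its parent is flat and it is neither the first nor the last child. Otherwise call it *bad*. These notions depend on the side.

Let $\psi(z)=z-1-\ln z\ge0$. The *energy* of a cell $C$ of level less than $h$ is

$$\varepsilon(C)=\frac1B\sum_{D\text{ child of }C}\psi\!\left(\frac{a(D)}{a(C)}\right).$$

**Claim 4.** *If $C$ is not flat, then $\varepsilon(C)\ge1/(3B^3)$. Moreover, summing over all cells of level less than $h$,*

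$$\sum_C|C|\,\varepsilon(C)\le\ln\frac{H(\mathcal L)}{\rho(\mathcal L)}.$$

**Proof.** The function $\psi$ decreases on $(0,1]$ and increases on $[1,\infty)$. Also, $\psi(1\pm x)\ge x^2/3$ for $0\le x\le1/2$. Taking $x=1/B$ gives the first statement.

The slope of a cell is the average of the slopes of its children. Therefore

$$|C|\,\varepsilon(C)=|C|\ln a(C)-\sum_{D\text{ child of }C}|D|\ln a(D).$$

The sum telescopes to $\ln a([0,1))-\sum_D|D|\ln a(D)$, where $D$ ranges over the cells of level $h$. The bound follows from (5). $\Box$

The number of bad cells is not continuous in $\mu$, so we use a continuous upper bound on it. For a cell $D$ with parent $C$, let

$$b(D)=3B^3\varepsilon(C)+\begin{cases}1&\text{if $D$ is the first or last child of $C$,}\\0&\text{otherwise.}\end{cases}$$

Then $b(D)\ge0$, and $b(D)\ge1$ if $D$ is bad. For $t\in[0,1)$, let $N(t)$ be the sum of $b(D)$ over both sides of $\mathcal L$ and over the $h$ cells $D$ of positive level that contain $t$. The *roughness* of rung $j$ is

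$$N_j=\frac1{|T_j|}\int_{T_j}N(t)\,dt.$$

**Lemma 2.** *Each $N_j$ is a continuous function of $\mu$. For every $\mu$, summing over all rungs of all ladders,*

$$\sum\rho_jN_j=O\big(s(h/B+B^3\lambda)\big).$$

**Proof.** The cells do not depend on $\mu$. The endpoints of $T_j$ and $Q_j$ are continuous in $\mu$, and $|T_j|\ge1/(2n)$. By (4) and (5), all slopes are continuous and positive. So every $b(D)$ is continuous. Finally, $N_j$ is a finite sum of terms $b(D)\,|D\cap T_j|/|T_j|$, and is continuous too.

On each level, the first and last children have total length $2/B$. For one ladder, Claim 4 thus gives

$$\sum_j\rho_jN_j=\rho(\mathcal L)\int_0^1N(t)\,dt\le\rho(\mathcal L)\left(\frac{4h}{B}+6B^3\ln\frac{H(\mathcal L)}{\rho(\mathcal L)}\right).$$

We have $\ln z\le\ln(rM)+z/(rM)$ for all $z>0$. By (1) and (2),

$$\sum_{\mathcal L}\rho(\mathcal L)\ln\frac{H(\mathcal L)}{\rho(\mathcal L)}\le2s\ln(rM)+1=O(s\lambda).$$

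Summing the bound for one ladder over all ladders, and using (1) again, proves the lemma. $\Box$

We can now define the coding of $\mathcal L$.

*Words.* Choose $t_j\in T_j$ with $N(t_j)\le N_j$. Let $\ell_j$ be the largest integer with $B^{-\ell_j}\ge|T_j|$, so that $0\le\ell_j\le h$. The word of rung $j$ is the cell of level $\ell_j$ that contains $t_j$.

*Tags.* Suppose that several rungs have the same word, of length $\ell$. Their intervals $T_j$ are disjoint, are longer than $B^{-\ell-1}$, and meet one cell of length $B^{-\ell}$. All but the first and last lie inside that cell, so there are at most $B+1$ such rungs. Give them distinct tags from $\{0,\dots,B\}$.

*Offsets.* Fix a side $Z$, and a cell $C$ of level $i-1<h$ with left endpoint $\alpha$. Round its slope by setting $\kappa(C)=\lfloor\log_{1+1/B}a(C)\rfloor$, and define

$$u(C)=(1+1/B)^{\kappa(C)}B^{-i},\qquad o_Z(C)=\left\lfloor\frac{P(\alpha)}{u(C)}\right\rfloor\bmod B.$$

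We define $\kappa$ in the same way on cells of level $h$.

#### 4.2.3 The label assignment

Within a flat cell $C$, passing from one child to the next moves the position by almost exactly $u(C)$. This lets us read a masked digit from a position.

**Lemma 3.** *Let $v\in Z_j$. The masked digits of rung $j$ on side $Z$ can be computed from $p(v)$ and $O(h+\lambda+\lambda N_j)$ bits of advice. The computation depends only on $n$, and takes time $(\log n)^{O(1)}$.*

**Proof.** Let $w_1\cdots w_\ell$ be the word of the rung. Let $C_0\supset\dots\supset C_\ell$ be the cells of levels $0,\dots,\ell$ that contain $t_j$. At most $N(t_j)\le N_j$ of the cells $C_1,\dots,C_\ell$ are bad.

Suppose that $C_i$ is good. Write $C=C_{i-1}$ and $u=u(C)$, and let $\alpha$ be the left endpoint of $C$. The interval $T_j$ meets $C_i$ and has length at most $B^{-i}$. Since $p(v)$ lies in the image of the closure of $T_j$,

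$$P\big(\alpha+(w_i-1)B^{-i}\big)\le p(v)\le P\big(\alpha+(w_i+2)B^{-i}\big).$$

Both arguments lie in the closure of $C$, because $1\le w_i\le B-2$. By flatness and the definition of $u$, the image under $P$ of each child of $C$ has length between $(1-1/B)u$ and $(1+1/B)^2u$. Hence

$$w_i-2\le(w_i-1)\Big(1-\frac1B\Big)\le\frac{p(v)-P(\alpha)}{u}\le(w_i+2)\Big(1+\frac1B\Big)^2\le w_i+5.$$

It follows that the integer

$$e_i=\lfloor p(v)/u\rfloor-\lfloor P(\alpha)/u\rfloor-w_i$$

lies in $\{-2,\dots,5\}$. The masked digit $z_i=w_i+o_Z(C)$ satisfies

$$z_i\equiv\lfloor p(v)/u\rfloor-e_i\pmod B,\qquad 0\le z_i<2B.\tag{6}$$

Flatness also gives $(1+1/B)^{-2}\le1-1/B\le a(C_i)/a(C)\le1+1/B$. Thus $|\kappa(C_i)-\kappa(C_{i-1})|\le2$.

The advice starts with $\ell$, $\kappa(C_0)$, and one bit giving the direction of the side. For each $i=1,\dots,\ell$, it then has a flag telling whether $C_i$ is good, followed by:

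- if $C_i$ is good, the integers $e_i$ and $\kappa(C_i)-\kappa(C_{i-1})$, and one bit telling whether $z_i\ge B$;
- if $C_i$ is bad, the integers $z_i$ and $\kappa(C_i)$.

By (5), all values of $\kappa$ are $O(B\log n)$ in absolute value. So the header and each bad level take $O(\lambda)$ bits, while each good level takes $O(1)$ bits. This gives the stated length.

The advice determines every $\kappa(C_i)$, and hence the number $u$ used at each level. At a good level, $z_i$ is recovered from (6). At a bad level, it is given explicitly. All calculations are exact operations on rational numbers with $(\log n)^{O(1)}$ bits. $\Box$

The *key* of a slot of $v$ consists of the advice of Lemma 3, together with the tag and the checks of its rung. It takes $O(\Delta+\lambda N_j)$ bits.

The label $L(v)$ consists of $p(v)$, followed by one *record* for each slot of $v$ in the original family. The record contains the row number, the side ($X$ or $Y$), the key of the slot, and the key of the corresponding slot in the outer ladder. Row numbers and field delimiters take $O(\lambda)$ bits per record.

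By (3), there is an absolute constant $K$ such that, for every $\mu$ and $v$,

$$|L(v)|\le F_v(\mu)+O(s\Delta),\qquad\text{where}\quad F_v(\mu)=\log\frac1{\omega(v)}+K\lambda\sum_{\text{slots of }v}N_j.\tag{7}$$

Here the sum is over the slots in the enlarged family, and $N_j$ is the roughness of the rung of the slot.

#### 4.2.4 The choice of the weights

Lemma 2 says that most vertices need little advice. The others should receive more weight, which shortens the description of their positions. But changing the weights moves all positions, and may make other rungs rough. We resolve this circularity with a fixed point.

**Lemma 4.** *There is a distribution $\mu$ such that $F_v(\mu)\le\log n+O(s\log^{4/5}n)$ for every vertex $v$.*

**Proof.** Each $F_v$ is continuous on the simplex of distributions, by Lemma 2 and because $\omega(v)\ge1/n$. We also have $\mu(X_j)+\mu(Y_j)\le\rho_j$ for every rung. Thus, for every $\mu$,

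$$\sum_v\mu(v)F_v(\mu)\le\log n+K\lambda\sum\rho_jN_j\le A,\tag{8}$$

where, by Lemma 2, $A$ can be chosen independently of $\mu$ with

$$A=\log n+O\big(s(\lambda h/B+B^3\lambda^2)\big)=\log n+O(s\log^{4/5}n).$$

Let $\eta_v(\mu)=\max\{0,F_v(\mu)-A\}$ and $\eta(\mu)=\sum_v\eta_v(\mu)$. The map

$$\mu\longmapsto\left(\frac{\mu(v)+\eta_v(\mu)}{1+\eta(\mu)}\right)_{v\in V}$$

is continuous and sends the simplex to itself. By Brouwer's theorem it has a fixed point $\mu$. At this point, $\eta_v(\mu)=\eta(\mu)\,\mu(v)$ for every $v$.

If $\eta(\mu)>0$, then $F_v(\mu)>A$ for every $v$ with $\mu(v)>0$. This contradicts (8). So $\eta(\mu)=0$, which means that $F_v(\mu)\le A$ for all $v$. $\Box$

The marker uses this distribution. Combining Lemma 4 with (7), we obtain the following.

**Corollary 1.** *Every label assigned by $\mathcal M$ has at most $\log n+O(s\Delta)$ bits.*

If we take $\mu$ uniform instead, then (7) and (8) give the same bound on the average label size. These labels can be computed in polynomial time from the layout. Indeed, all slopes are rational, there are $O(nB)$ cells, and it suffices to choose each $t_j$ in as few bad cells as possible.

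### 4.3 The decoder $\mathcal D$

Given $L(x)$ and $L(y)$, the decoder compares $p(x)$ with $p(y)$ to find the order of the vertices. For each row, it then proceeds as follows.

1. It looks for a record of that row with side $X$ in $L(x)$, and for one with side $Y$ in $L(y)$. If either is missing, it answers no.
2. From the two outer keys and the two positions, it recovers the masked digits by Lemma 3 and tests D1 and D2. If the test fails, it answers no.
3. It runs the same test on the two remaining keys, and returns the result.

**Lemma 5.** *The decoder answers yes if and only if the row joins $(x,y)$. It runs in time $(\log n)^{O(1)}$.*

**Proof.** A vertex has at most one record for a given row and side, since the spans in a row are disjoint. If a record is missing in step 1, the row does not join $(x,y)$.

Otherwise, the two outer keys belong to the outer ladder of this row. By Claim 1, step 2 succeeds exactly when the two slots belong to the same ladder of the row. In that case Claim 1 applies to that ladder, and step 3 succeeds exactly when the two rungs are the same.

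The time bound follows from Lemma 3, as there are at most $\log^3n$ rows. $\Box$

The labels are distinct because the positions are. Corollary 1 and Lemma 5 therefore prove Theorem 2, and with it Theorem 1.

## 5 First-order queries

A rung may join many vertices to many others. This allows Theorem 2 to answer queries beyond adjacency. A *colored graph* is a graph with a fixed finite list of unary predicates.

**Theorem 3.** *Fix $k$ and a first-order formula $\varphi(x_1,\dots,x_d)$, $d\ge1$, in the language of colored graphs. Colored graphs with at most $n$ vertices and queue number at most $k$ have labels of $\log n+O_{k,\varphi}(\log n/\sqrt{\log\log n})$ bits, such that the truth of $\varphi(v_1,\dots,v_d)$ can be decided from $L(v_1),\dots,L(v_d)$.*

We use two known results. Call a function $f$ on the vertices *guided* if $f(v)$ is always $v$ or a neighbor of $v$.

- The graphs of queue number at most $k$ form a class of bounded expansion [25].
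- For every class of colored graphs of bounded expansion and every first-order formula $\varphi$, there is a quantifier-free formula $\varphi'$ over finitely many additional unary predicates and unary functions, with the following property. On every graph of the class, the new symbols can be interpreted so that all functions are guided, and $\varphi$ and $\varphi'$ hold on the same tuples. This is due to Dvořák, Král' and Thomas [16]; we use the formulation in [24, Section 2.2].

**Proof of Theorem 3.** Replace $\varphi$ by $\varphi'$, and fix a layout with $k$ queues.

By the proof of Claim 2, each edge of a queue is the last with its left end or the last with its right end. So there are $2k$ guided functions $g_i$ such that $x$ and $y$ are adjacent exactly when $x\ne y$ and, for some $i$, $g_i(x)=y$ or $g_i(y)=x$. Using these functions, we remove the adjacency relation from $\varphi'$.

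Every atom now either involves a single variable, or has the form $f(x)=f'(y)$, where $f$ and $f'$ are compositions of boundedly many guided functions. An atom of the first kind is stored as one bit in each label.

Call a function *$c$-monotone* if its domain can be split into $c$ parts, on each of which it is non-decreasing. A guided function $f$ is $(2k+1)$-monotone. One part consists of its fixed points. The other vertices $v$ are classified by the queue containing the edge between $v$ and $f(v)$, and by whether $f(v)>v$. If $v<v'$ were in the same part and $f(v)>f(v')$, the two edges would nest. Moreover, a composition of a $c$-monotone and a $c'$-monotone function is $cc'$-monotone.

Consider an atom $f(x)=f'(y)$. Take a part $U$ on which $f$ is non-decreasing, and a part $U'$ on which $f'$ is. The pairs

$$\big(\{x\in U:f(x)=z\},\ \{y\in U':f'(y)=z\}\big),\qquad z\in f(U)\cap f'(U'),$$

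listed by increasing $z$, form a ladder (unless there are none). Over all choices of $U$ and $U'$, these ladders join exactly the pairs that satisfy the atom.

Make each such ladder a row. The number of rows, and hence the load, is $O_{k,\varphi}(1)$. The labels of Theorem 2 determine all atoms of the second kind, and so the decoder can evaluate $\varphi'$. $\Box$

## 6 Conclusion

Labels of $(1+o(1))\log n$ bits do not require small separators: a layout with a bounded number of stacks and queues is enough. For planar graphs, Theorem 1 and the four-page theorem of Yannakakis [27] give a proof of this label size that does not use product structure.

Three questions remain. The first is the true order of the second term. The second is whether the weights of Lemma 4 can be found in polynomial time. The third is whether labels of this size can *compare* two rungs of a ladder, rather than only test them for equality. Through chain decompositions [28], a positive answer would give reachability labels of $(1+o(1))\log n$ bits for all partial orders of bounded width.
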